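\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{quest}[thm]{Question}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Nef}{Nef}
\newcommand{\NE}{\overline{\mathrm{NE}}}
\newcommand{\m}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ol}[1]{\overline{#1}}

\begin{document}
\title[Flops for Gorenstein canonical threefolds]{Existence of flops for Gorenstein canonical threefolds in every characteristic}
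\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a projective threefold with Gorenstein canonical singularities over an algebraically closed field of characteristic $p>0$, where $p=2$ and $p=3$ are allowed. We prove that $\bigoplus_{n\ge0}\cO_X(nD)$ is finitely generated for every Weil divisor $D$, and that every flopping contraction of $X$ has a flop. We also show that $\Q$-factorial terminalizations of $X$ exist, and that they are Gorenstein, finite in number and connected by flops.
\end{abstract}

\maketitle

\section*{Introduction}

We fix an algebraically closed field $k$ of characteristic $p>0$. A threefold is a normal quasi-projective variety of dimension three over $k$, and the word Gorenstein always includes the Cohen--Macaulay property. For a Weil divisor $D$ on a normal scheme $X$, we put
\[
\cR(X,D)=\bigoplus_{n\ge0}\cO_X(nD).
\]
If this algebra is finitely generated, then its $\Proj$ is a small modification of $X$ on which $D$ is $\Q$-Cartier and relatively ample. A projective birational morphism $f\colon Y\to X$ of threefolds is \textit{crepant} if $K_X$ is $\Q$-Cartier and $K_Y=f^*K_X$. If in addition $Y$ is $\Q$-factorial and terminal, we call $Y$ a \textit{minimal model} of $X$.

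\par\vspace{2mm}
In characteristic zero, Reid \cite{Re1,Re2} constructed a crepant terminal modification of every canonical threefold $X$. Kawamata \cite{Ka} then proved that $\cR(X,D)$ is always finitely generated, which gives minimal models and flops; see also \cite{Ko1} and \cite[Chapter 6]{KM}.

For $p>5$, these results follow from the minimal model program of Hacon--Xu \cite{HX} and Birkar \cite{Bi}, which Hacon and Witaszek \cite{HW1} extended to $p=5$. For $p=2,3$, the full program is not available. Hacon and Witaszek \cite{HW2} ran it on a log resolution of a $\Q$-factorial threefold, with the exceptional divisor in the boundary, and Koll\'ar \cite{Ko3} removed the $\Q$-factoriality. Over a klt threefold $X$, however, this process simply returns to $X$, and it does not make a given Weil divisor $\Q$-Cartier. Tanaka \cite{Ta2} treated flops of \textit{smooth} threefolds for all $p$, by studying elliptic surface singularities over imperfect fields. This leaves the following problem.

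\par\vspace{2mm}\noindent
{\bf Question.} Let $X$ be a Gorenstein canonical threefold, with $p$ arbitrary.
\begin{enumerate}
\item Does $X$ have a minimal model?
\item Is $\cR(X,D)$ finitely generated for every $D$? Do flops of $X$ exist?
\end{enumerate}

\par\vspace{2mm}
We answer the first question for every $X$, and the second for projective $X$. To our knowledge, both answers are new for $p=2,3$.

\par\vspace{2mm}\noindent
{\bf Theorem (see Theorems \ref{t:model} and \ref{t:main}).}
Every Gorenstein canonical threefold $X$ has a Gorenstein minimal model. Suppose that $X\to Z$ is a crepant morphism of projective threefolds, for example the identity. Then the following hold.
\begin{enumerate}
\item $\cR(Z,D)$ is finitely generated for every Weil divisor $D$ on $Z$.
\item $Z$ has only finitely many minimal models. They are all Gorenstein, and they are connected by flops.
\end{enumerate}
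In particular, every flopping contraction of a projective Gorenstein canonical threefold has a flop.

\par\vspace{2mm}
Section 2 replaces the vanishing theorem in Reid's argument by the Gorenstein property of a normal tangent cone. Section 3 treats compound Du Val points and constructs minimal models. Section 4 proves finite generation. We do not know whether the targets of divisorial contractions remain Cohen--Macaulay, so we arrange that proof to perform flops on terminal models only.

\section{Preliminaries}

We follow \cite{KM} for discrepancies and singularities of pairs. Over a complete local ring, discrepancies are defined by means of dualizing sheaves. Threefolds have projective log resolutions by \cite{CP}.

A \textit{crepant divisor} over $X$ is an exceptional divisor of discrepancy zero. An exceptional divisor over a regular scheme has positive discrepancy. Hence the crepant divisors over a canonical threefold all appear on any resolution, and so they are finite in number. For a two-dimensional canonical singularity, a resolution is crepant if and only if it is the minimal one. In particular, terminal threefolds have isolated singularities.

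If $\cR(X,nD)$ is finitely generated for some $n\ge1$, then so is $\cR(X,D)$. Indeed, each $\bigoplus_m\cO_X((mn+i)D)$ is locally isomorphic to an ideal of $\cR(X,nD)$.

\begin{defn}[cf.\ \cite{Re1}]
A closed point $x$ of a threefold $X$ is a \textit{cDV point} if $\cO_{X,x}/(t)$ is a regular surface germ or a rational double point for some $t$ in the maximal ideal.
\end{defn}

The local rings of a Gorenstein canonical threefold are pseudo-rational in the sense of \cite{LT}, so the next theorem applies to them. A bar denotes integral closure.

\begin{thm}[{\cite[Theorem 2.1]{LT}, \cite{Hu}, \cite[Theorem 1]{It1}}]\label{t:BS}
Let $Q$ be a parameter ideal of a three-dimensional pseudo-rational local ring. Then for all $n\ge1$,
\[
\ol{Q^{n+2}}\subset Q^n\qquad\text{and}\qquad Q^n\cap\ol{Q^{n+1}}=Q^n\,\ol{Q}.
\]
\end{thm}

We recognize rational double points by Lipman's criterion, which holds for all $p$.

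\begin{prop}[cf.\ {\cite[\S24]{Li}}]\label{p:RDP}
Let $g=g_2+g_3+\cdots\in k[[x,y,z]]$ define an isolated singularity, where $g_i$ is a form of degree $i$. It is a rational double point in each of the following cases.
\begin{enumerate}
\item $g_2$ is not a square.
\item $g_2=x^2$, and $g_3(0,y,z)$ is not a cube.
\item $g_2=x^2$ and $g_3(0,y,z)=y^3$, and the coefficients $a,b,c,d$ of $xz^2,z^4,yz^3,z^5$ satisfy either $a^2\ne4b$, or $a=b=0$ and $(c,d)\ne(0,0)$.
\end{enumerate}
\end{prop}

\begin{prop}[cf.\ {\cite[Theorem 12.1]{Li}}]\label{p:Lip}
Let $Y$ be proper over a Noetherian local ring, with fibers of dimension at most one and $H^1(\cO_Y)=0$. Let $L$ be a line bundle of non-negative degree on every curve of the closed fiber. Then $L$ is globally generated and $H^1(L)=0$. If all these degrees are zero, then $L\cong\cO_Y$.
\end{prop}

\begin{thm}[Artin \cite{Ar}]\label{t:Artin}
Let $A$ be a complete local $k$-algebra with residue field $k$, and let $t$ be a non-zero-divisor such that $A/(t)$ is a rational double point. Then there is a finite extension $k[[t]]\subset k[[s]]$ such that $A'=A\otimes_{k[[t]]}k[[s]]$ has a \emph{simultaneous resolution}. This is a projective birational morphism $\cY\to\Spec A'$ such that $\cY$ is flat over $k[[s]]$ and $Y_0=\{s=0\}$ is the minimal resolution of $\Spec A/(t)$.
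\end{thm}

The following lemma will supply the normality of our blow-ups.

\begin{lem}\label{l:normal}
Let $g\colon Y\to X$ be a proper birational morphism of integral excellent Gorenstein schemes. Assume that $X$ is normal and that $\omega_Y\cong\cO_Y$ locally over $X$. Then a local generator $\theta$ of $\omega_X$ generates $\omega_Y$. If $X$ is canonical, then $Y$ is normal and canonical.
\end{lem}

\begin{proof}
We have $g_*\cO_Y=\cO_X$, so the trace $g_*\omega_Y\to\omega_X$ is a map of line bundles. It is bijective in codimension one, hence bijective, and $\theta$ generates $\omega_Y$. The canonical sheaf of the normalization of $Y$ is $\mathfrak c\,\omega_Y$, where $\mathfrak c$ is the conductor. If $X$ is canonical, this sheaf contains $\theta$. Thus $\mathfrak c=\cO_Y$. Discrepancies over $Y$ and over $X$ then coincide.
\end{proof}

We finish with the results of birational geometry that we need. None of them restricts $p$.

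\begin{thm}[Keel {\cite[Theorems 0.5 and 0.6]{Ke}}]\label{t:Keel}
Let $Y$ be a $\Q$-factorial projective threefold.
\begin{enumerate}
\item Let $L$ be a line bundle such that $L$ and $L-K_Y$ are nef and big. Then there is a morphism $h\colon Y\to V$ to a proper algebraic space, with $h_*\cO_Y=\cO_V$, which contracts exactly the subvarieties on which $L$ is not big.
\item Let $\Delta$ be a $\Q$-divisor with coefficients in $[0,1]$ such that a positive multiple of $K_Y+\Delta$ is linearly equivalent to an effective divisor. Then $\NE(Y)$ is generated by $\NE(Y)_{K_Y+\Delta\ge0}$ and countably many classes of curves, whose rays do not accumulate in the half-space $K_Y+\Delta<0$.
\end{enumerate}
\end{thm}

\begin{thm}[Koll\'ar {\cite[Theorems 1 and 9]{Ko3}}, with \cite{KW}]\label{t:Kollar}
Let $U$ be a klt threefold. There are a log resolution $W_0\to U$ and projective birational morphisms of threefolds over $U$,
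\[
W_i\xrightarrow{\ \phi_i\ }V_i\longleftarrow W_{i+1}\quad(0\le i<m),\qquad W_m=U,
\]
with the following properties. Let $E^i$ be the reduced exceptional divisor of $W_i\to U$. Then $(W_i,E^i)$ is dlt, the components of $E^i$ are $\Q$-Cartier, and $-(K_{W_i}+E^i)$ is $\phi_i$-ample. The exceptional locus of $\phi_i$ lies in one component of $E^i$, and $W_{i+1}\to V_i$ is small or an isomorphism.
\end{thm}

The proof of the next corollary is the usual argument for pl-contractions (cf.\ \cite{HW2}).

\begin{cor}\label{c:descent}
Let $h\colon Y\to U$ be a projective birational morphism of threefolds, with $U$ klt. Let $L$ be a Cartier divisor on $Y$ that is numerically trivial over $U$. Then $h_*L$ is $\Q$-Cartier and $L=h^*h_*L$.
\end{cor}

\begin{proof}
Pull $L$ back to a common resolution of $Y$ and $W_0$, and push it forward to a divisor $L_0$ on $W_0$. By the negativity lemma, $L$ and $L_0$ have the same pullback. So $L_0$ is numerically trivial over $U$.

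Suppose that its transform $L_i$ on $W_i$ is $\Q$-Cartier and numerically trivial over $U$. Let $S$ be a component of $E^i$ containing the exceptional locus of $\phi_i$. Since the pair is dlt, $S$ is regular in codimension one. Since $S$ is $\Q$-Cartier, Grothendieck's connectedness theorem shows that the punctured spectrum of $\widehat\cO_{S,s}$ is connected for each closed point $s$. Hence the normalization $S^\nu\to S$ is a universal homeomorphism.

For small $\epsilon>0$, adjunction for $K_{W_i}+S+(1-\epsilon)(E^i-S)$ gives a klt pair on $S^\nu$ whose log canonical divisor is anti-ample over $V_i$. By the base point free theorem for surfaces \cite[Theorem 4.2]{Ta1}, $L_i|_{S^\nu}$ is semiample over $V_i$. In characteristic $p$, semiampleness is unaffected by finite universal homeomorphisms \cite[Lemma 1.4]{Ke}, and relative semiampleness can be tested on all fibers \cite[Theorem 1.1]{CT}. Therefore $L_i$ is $\phi_i$-semiample. Being numerically trivial over $V_i$, it is the pullback of a $\Q$-Cartier divisor on $V_i$. So $L_{i+1}$ is again $\Q$-Cartier and numerically trivial over $U$.

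It follows that $L_m=h_*L$ is $\Q$-Cartier. The negativity lemma gives $L=h^*h_*L$.
\end{proof}

\section{Crepant blow-ups of points which are not cDV}

In this section, $X$ is a Gorenstein canonical threefold, $(A,\m)$ is its local ring at a closed point, and $Q$ is a minimal reduction of $\m$. Our goal is the following statement, due to Reid \cite{Re1} in characteristic zero.

\begin{thm}\label{t:Reid}
If the point $\m$ is not cDV, then there is a crepant morphism $Y\to X$, with $Y$ Gorenstein and canonical, which has an exceptional divisor over that point.
\end{thm}

The proof rests on two lemmas on filtrations. We write $a(G)$ for the $a$-invariant of a graded ring $G$.

\begin{lem}[cf.\ \cite{GN}]\label{l:filt}
Let $A=F_0\supset F_1\supset\cdots$ be a multiplicative filtration with Noetherian Rees algebra, where $F_n$ is $\m$-primary for $n\ge1$. Assume that $G=\bigoplus F_n/F_{n+1}$ is Gorenstein with $a(G)=-1$, and that its homogeneous localization at each point of $\Proj G$ has a unit of degree one. Then $Y=\Proj\bigoplus F_n$ is normal, Gorenstein and crepant over $\Spec A$.
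\end{lem}

\begin{proof}
The extended Rees algebra $R'$ has a non-zero-divisor $u$ of degree $-1$ with $R'/(u)=G$. Hence $R'$ is Gorenstein and $\omega_{R'}\cong R'(a(G)+1)=R'$. By the assumption on units, the locus in $\Spec R'$ where some element of positive degree is invertible is a $\mathbb G_m$-torsor over $Y$. Thus $Y$ is Gorenstein, and $\omega_Y$ is the sheaf associated with $\omega_{R'}$, namely $\cO_Y$. Now apply Lemma \ref{l:normal}.
\end{proof}

The next lemma combines a computation of Itoh \cite[Theorem 3]{It2} with the socle argument used for surfaces by Okuma, Watanabe and Yoshida \cite[Theorem 2.1 and Proposition 2.4]{OWY}. For ordinary tangent cones, compare Sally \cite{Sa}.

\begin{lem}\label{l:cone}
If $\ol{\m^2}\not\subset Q$, then $F_n=\ol{\m^n}$ satisfies the assumptions of Lemma \ref{l:filt}.
\end{lem}

\begin{proof}
We have $F_n=\ol{Q^n}$. By Theorem \ref{t:BS}, $\m F_2\subset F_3\subset Q$. Since $A/Q$ has a simple socle, $Q+F_2=Q:\m$. For $n\ge1$, the module $Q^n/Q^{n+1}$ is free over $A/Q$, so the same theorem gives
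\[
F_{n+2}\subset Q^n\cap(Q^{n+1}:\m)=Q^n(Q:\m)=Q^{n+1}+Q^nF_2.
\]
As $Q^{n+1}\cap F_{n+2}=Q^{n+1}\m\subset Q^nF_2$, we get $F_{n+2}=Q^nF_2$. In particular the Rees algebra is Noetherian.

Together with $Q\cap F_2=Q\m$, this shows $Q\cap F_n=QF_{n-1}$ for all $n\ge1$. By the Valabrega--Valla criterion \cite{VV}, three generators of $Q$ give a regular sequence of degree one in $G$. The quotient by this sequence is
\[
k\ \oplus\ \m/(Q:\m)\ \oplus\ (Q:\m)/Q.
\]
A socle element of degree one is represented by an element of $Q:\m$, so it is zero. The socle is therefore the one-dimensional part of degree two. Hence $G$ is Gorenstein with $a(G)=2-3=-1$. The condition on units holds because $G$ has a system of parameters of degree one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Reid}]
It is enough to find a filtration as in Lemma \ref{l:filt}, since its blow-up extends to $X$. By Lemma \ref{l:cone}, we may assume $\ol{\m^2}\subset Q$. Then $\m/Q$ is the socle of $A/Q$, so $A/Q$ has length two. Thus
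\[
\widehat A=k[[x,y,z,w]]/(f),\qquad f=f_2+f_3+\cdots,\quad f_2\ne0,
\]
where $x,y,z,w\in\m$ and $f_i$ is a form of degree $i$.

We cut by linear forms in these coordinates, each perturbed by a general element of $\m^6$. By Bertini's theorem on the punctured neighborhood, such a section has an isolated singularity. The perturbation does not alter the coefficients in Proposition \ref{p:RDP}. Since the point is not cDV, no such section satisfies a condition of that proposition.

If $f_2$ is not a square, neither is its restriction to a general hyperplane. So we may take $f_2=x^2$, and then $\m=Q+(x)$. Put $c=f_3(0,y,z,w)$. If $c=0$, then $x^2\in x\m^2+\m^4$. This gives $x\in\ol{\m^2}\subset Q$, which is impossible. If $c$ is not a cube, neither is its restriction to a general line in $\mathbb P^2$. So we may take $c=y^3$.

Give $x,y,z,w$ the weights $3,2,1,1$. The part of $f$ of weight less than six is
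\[
xh_2+h_4+yh_3+h_5,
\]
where $h_i$ is a form of degree $i$ in $z,w$. The section $w=\lambda z$, for general $\lambda$, shows that $h_2^2=4h_4$. If $p\ne2$, completing the square makes $h_2=h_4=0$.

If $p=2$, then $h_2=0$, and we claim that $h_4$ is a square. Otherwise $\partial h_4/\partial w\ne0$. Take the section $w=\lambda z+\mu y$, and substitute $x+\sqrt{h_4(1,\lambda)}\,z^2$ for $x$. The coefficients of $xz^2$ and $z^4$ are then zero. The coefficient of $yz^3$ is
\[
\mu\,\frac{\partial h_4}{\partial w}(1,\lambda)+(\text{terms independent of }\mu),
\]
which is non-zero for general $\lambda,\mu$. This contradiction proves the claim. So a substitution $x\mapsto x+\sqrt{h_4}$ again makes $h_2=h_4=0$.

These substitutions preserve $f_2$ and $c$. The section $w=\lambda z$ now shows that $h_3=h_5=0$. Hence the initial form $f^*$ of $f$ has weight six, and $f^*\equiv x^2+y^3$ modulo $(z,w)$.

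Let $F_n$ be generated by the monomials of weight at least $n$. Then $G=k[x,y,z,w]/(f^*)$ is Gorenstein with $a(G)=6-7=-1$. At a point of $\Proj G$, either $z$ or $w$ is a unit, or both $x$ and $y$ are. In the latter case $x/y$ is a unit of degree one. So Lemma \ref{l:filt} applies.
\end{proof}

\begin{exam}
Let $p=2$ and $f=x^2+y^3+z^3w+w^7$, which defines an isolated singularity. For $\lambda\ne0$, the section $w=\lambda z$ is isomorphic to $x^2+y^3+z^7=0$ and is not rational. The point is nevertheless cDV, because the section $w=y$ is of type $E_7$. So the parameter $\mu$ in the proof is needed.
\end{exam}

\section{Existence of minimal models}

We now turn to the first part of the Question.

\begin{thm}\label{t:model}
Every Gorenstein canonical threefold has a Gorenstein minimal model.
\end{thm}

As in \cite{Re2,Ka}, we handle cDV points by simultaneous resolution. Flops come from the covering involution of a double point, an idea taken from \cite{Ko1}.

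\begin{lem}\label{l:inv}
Let $B$ be a normal local domain that is finite of degree at most two over a power series ring $P$. Let $h\colon Y\to\Spec B$ be a small projective birational morphism, with $Y$ normal, which is not an isomorphism. Let $D$ be a divisor such that $-D$ is $h$-ample. Then $\cR(\Spec B,h_*D)$ is finitely generated, and its $\Proj$ is isomorphic to $Y$ as a $P$-scheme.
\end{lem}

\begin{proof}
Put $D'=h_*D$. The algebra $\cR(\Spec B,-D')$ is finitely generated, with $\Proj$ equal to $Y$. In particular $D'$ has infinite order in $\Cl(B)$. If $B=P$, or if the extension is purely inseparable, then taking norms to the factorial ring $P$ shows that $2\Cl(B)=0$. So the extension has a non-trivial automorphism $\sigma$. The divisor $D'+\sigma D'$ comes from $P$ and is principal. Thus $\sigma$ induces an isomorphism between the algebras of $D'$ and $-D'$.
\end{proof}

\begin{prop}\label{p:cDV}
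Let $X$ be a Gorenstein canonical threefold whose closed points are all cDV.
\begin{enumerate}
\item For each closed point $x$, the group $\Cl(\cO_{X,x})$ is finitely generated, and no crepant divisor has center $x$.
\item For each Weil divisor $D$, the algebra $\cR(X,D)$ is finitely generated and its $\Proj$ is Gorenstein.
\item If $X$ is singular along a curve, then there is a crepant morphism $Y\to X$ which has an exceptional divisor, with $Y$ Gorenstein.
\end{enumerate}
\end{prop}

\begin{proof}
For a singular closed point $x$, apply Theorem \ref{t:Artin} to $A=\widehat\cO_{X,x}$. The ring $A'$ is normal and Gorenstein, since $A'/(s)$ is. It is faithfully flat over $\cO_{X,x}$. The scheme $\cY$ is regular, and $H^1(\cO_\cY)=0$ by Nakayama's lemma.

Let $C_1,\dots,C_r$ be the $(-2)$-curves on $Y_0$. Their degrees identify $\Pic\cY$ with $\Z^r$. Injectivity follows from Proposition \ref{p:Lip}. Surjectivity holds because $A'$ is complete, so that each $C_i$ has a transversal divisor missing the other curves. In particular $\omega_\cY\cong\cO_\cY$. By Lemma \ref{l:normal}, $\cY$ is crepant over $A'$, and so $A'$ is canonical.

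If $L$ is nef on $\cY$, it is globally generated, and $H^0(\cY,L^n)/sH^0(\cY,L^n)=H^0(Y_0,L^n)$ for $n\ge0$. Put
\[
\cY_L=\Proj\bigoplus_{n\ge0}H^0(\cY,L^n).
\]
Its divisor $s=0$ is obtained from $Y_0$ by contracting the $L$-trivial curves. This divisor has only rational double points, so $\cY_L$ is Gorenstein.

\par\vspace{1mm}
(1) The group $\Cl(\cO_{X,x})$ embeds in $\Cl(A')$, which is a quotient of $\Pic\cY$. Suppose that $E$ is a crepant divisor with center $x$. Let $W$ be an open subset of a resolution of $X$ which meets $E$ and on which a generator $\theta$ of $\omega_{X,x}$ generates $\omega_W$. Then $W\times_X\Spec A'$ is Gorenstein and birational to $\Spec A'$, and $\theta$ generates its canonical sheaf. A divisor over $E$ on its normalization therefore has discrepancy at most zero over $A'$. But the center of this divisor on $\cY$ lies in $\bigcup C_i$, so its discrepancy is positive. This is a contradiction.

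\par\vspace{1mm}
(2), (3) We choose an open subset $j\colon X^\circ\hookrightarrow X$ with finite complement, a crepant morphism $g\colon U\to X^\circ$ with $U$ Gorenstein, and a $g$-ample line bundle $L$.

For (2), recall that two-dimensional rational singularities have finite class groups \cite[Proposition 17.1]{Li}. After replacing $D$ by a multiple, we may assume that it is Cartier on such an $X^\circ$. Take $U=X^\circ$ and $L=\cO(D)$. For (3), spread out the minimal resolutions at the generic points of the singular curves to get $U$. Take $L=\cO(-F)$, where $F$ is effective, exceptional and $g$-anti-ample.

Put $\cR=\bigoplus_{n\ge0}j_*g_*L^n$. It has coherent graded pieces, it is finitely generated over $X^\circ$, and in case (2) it equals $\cR(X,D)$. We may assume that $X^\circ$ contains the smooth locus. Let $x\notin X^\circ$, and let $A'$ and $\cY$ be as above.

By Lemma \ref{l:normal}, $U'=U\times_X\Spec A'$ is normal and crepant over the punctured spectrum of $A'$. At a prime of height two, the minimal resolution of $U'$ and the scheme $\cY$ are both crepant resolutions, so they agree. Hence $\cY^\circ=\cY\setminus\bigcup C_i$ maps to $U'$. The pullback of $L$ extends to a line bundle on $\cY$, again written $L$. Flat base change gives
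\[
\cR_x\otimes A'=\bigoplus_{n\ge0}H^0(U',L^n)=\bigoplus_{n\ge0}H^0(\cY,L^n).
\]

We now modify $\cY$, keeping $\cY^\circ$, until $L$ is nef (cf.\ \cite[\S4]{LM}). Suppose $LC_i<0$. Let $h\colon\cY\to\cY_M$ be given by a line bundle $M$ of degree zero on $C_i$ and of degree one on the other curves. Then $-L$ is $h$-ample. As $L$ is nef over the punctured spectrum, $h$ contracts only $C_i$.

The completed local ring of $\cY_M$ at $h(C_i)$ is an $A_1$-singularity modulo $s$. It is therefore of degree two over a subring $k[[s,u,v]]$. By Lemma \ref{l:inv} and faithfully flat descent, $\bigoplus h_*L^n$ is finitely generated. Its $\Proj$, say $\cY^+$, becomes isomorphic to $\cY$ over that completion, by an isomorphism fixing $s$. So $\cY^+$ is again a simultaneous resolution. Its special fiber is identified with $Y_0$, and the transform $L^+$ satisfies $L^+C_i>0$.

To see that this process stops, fix a section of $L$ which is not identically zero on $Y_0$. It is also a section of $L^+$. The two effective divisors that it cuts on $Y_0$ agree away from $C_i$. Since $L^+C_i>LC_i$ and $C_i^2<0$, the coefficient of $C_i$ has decreased. This can happen only finitely often.

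So we may assume that $L$ is nef. Then $\cR_x\otimes A'$ is finitely generated, with $\Proj$ equal to $\cY_L$. By descent, $\cR$ is finitely generated, and $Y=\Proj\cR$ is normal and Gorenstein, with fibers of dimension at most one over $X\setminus X^\circ$. Over $X^\circ$ it coincides with $U$. Hence $Y\to X$ is crepant, and (2) and (3) follow.
\end{proof}

\begin{cor}\label{c:terminal}
A Gorenstein canonical threefold is terminal if and only if its singularities are isolated cDV points.
\end{cor}

\begin{proof}
Combine Theorem \ref{t:Reid} and Proposition \ref{p:cDV} (1).
\end{proof}

For a different approach to Gorenstein terminal points, through elliptic surface singularities, see \cite{Ta2}.

\begin{proof}[Proof of Theorem \ref{t:model}]
If $X$ is not terminal, then Theorem \ref{t:Reid} or Proposition \ref{p:cDV} (3) applies. Either one gives a Gorenstein crepant modification with fewer crepant divisors. So we may assume that $X$ is terminal.

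By Proposition \ref{p:cDV} (1), $\Cl(X)/\Pic(X)$ then has finite rank. If a divisor $D$ is not $\Q$-Cartier, replace $X$ by $\Proj\cR(X,D)$. This is a small modification, so it is terminal, and it is Gorenstein by Proposition \ref{p:cDV} (2). The rank drops at each such step, and we arrive at a $\Q$-factorial threefold.
\end{proof}

\section{Finite generation of $\cR(Z,D)$ and existence of flops}

This section answers the second part of the Question.

\begin{thm}\label{t:main}
Let $X\to Z$ be a crepant morphism of projective threefolds, with $X$ Gorenstein and canonical.
\begin{enumerate}
\item $\cR(Z,D)$ is finitely generated for every Weil divisor $D$ on $Z$.
\item $Z$ has only finitely many minimal models. They are all Gorenstein, and they are connected by flops.
\end{enumerate}
\end{thm}

Note that $Z$ is not assumed to be Cohen--Macaulay. By Theorem \ref{t:model}, it has a Gorenstein minimal model $f\colon Y\to Z$, which we fix. The statements below apply equally to any other such pair $(Y,Z)$.

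\begin{prop}\label{p:bpf}
The cone $\Nef(Y/Z)$ is rational polyhedral, and every $f$-nef Cartier divisor $L$ is $f$-semiample.
\end{prop}

\begin{proof}
Let $H$ be the pullback of an ample divisor on $Z$. After scaling, write $H\sim A+G$ with $A$ ample and $G$ effective. Take $N$ such that $NH\pm K_Y$ are nef and big. Put $\Delta=\epsilon G+H'$, where $\epsilon>0$ is small and rational, and $H'\sim_\Q NH$ is effective with small coefficients.

On the face $\NE(Y)\cap H^\perp$, the class $K_Y+\Delta$ agrees with $-\epsilon A$. By Theorem \ref{t:Keel} (2), $\NE(Y)$ is generated by finitely many curves together with its closed subcone on which $K_Y+\Delta+\frac{\epsilon}{2}A\ge0$. The divisor $H$ is positive on that subcone minus the origin. Hence the face is generated by finitely many curves, which proves the first assertion.

It also follows that $L+nH$ is nef for large $n$. Adding a larger multiple of $H$, we may assume that $L$ and $L-K_Y$ are nef and big, and that $f$ contracts every $L$-trivial curve. Let $h\colon Y\to V$ be given by Theorem \ref{t:Keel} (1). Then $f$ factors through $V$. So $K_V$ is the pullback of $K_Z$, and $V$ is canonical.

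Apply Corollary \ref{c:descent} on an affine \'etale cover of $V$. It shows that a multiple of $L$ is the pullback of a line bundle on $V$. By the defining property of $h$, this line bundle has positive top self-intersection on every subvariety of $V$. It is ample by the Nakai--Moishezon criterion for algebraic spaces \cite[Theorem 3.11]{Ko2}.
\end{proof}

Thus every face of the relative cone of curves can be contracted. Moreover, an $f$-numerically trivial divisor is $\Q$-linearly equivalent to a pullback from $Z$. So strict transform identifies the spaces $N^1(Y/Z)$ for models that are isomorphic in codimension one.

\begin{prop}\label{p:flop}
Suppose that the contraction $h\colon Y\to V$ of an extremal ray over $Z$ is small. Then its flop $Y^+$ exists and is a Gorenstein minimal model of $Z$. It is smooth if and only if $Y$ is.
\end{prop}

\begin{proof}
We first show that $V$ is Gorenstein. For this we may take $V$ affine and $\omega_Y$ of finite order in $\Pic Y$. Every line bundle on $Y$ then has a non-zero section. By Serre vanishing, there is an effective Cartier divisor $G$ with $H^1(\omega_Y^j(-G))=0$ for all $j\in\Z$. For $q=p^e$, the trace of the Frobenius morphism $F^e$ gives a map
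\[
F^e_*\bigl(\omega_Y^{1+q(j-1)}(-G)\bigr)\longrightarrow\omega_Y^j.
\]
For large $e$ it is surjective on the smooth locus, hence outside a finite set. The fibers of $h$ have dimension at most one, so $H^2$ vanishes on coherent sheaves. Therefore $H^1(\omega_Y^j)=0$ for all $j$.

The cases $j=0,1$ and Grothendieck duality show that $V$ is Cohen--Macaulay with $\omega_V=h_*\omega_Y$. This sheaf is invertible by Proposition \ref{p:Lip}. So $V$ is Gorenstein.

Since $h$ is small, $V$ is terminal. By Corollary \ref{c:terminal}, its completed local rings have degree at most two over power series rings. Let $D$ be negative on the ray. By Lemma \ref{l:inv}, $Y^+=\Proj\cR(V,h_*D)$ exists. Over each completed local ring of $V$, it is isomorphic to $Y$ as a scheme. Hence it is Gorenstein, and it is smooth exactly when $Y$ is. It is terminal because it is small over $V$.

Finally, every divisor on $Y$ is $\Q$-linearly equivalent to a rational multiple of $D$ plus a pullback from $V$, by Proposition \ref{p:bpf}. So $Y^+$ is $\Q$-factorial.
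\end{proof}

We call such a flop a \textit{$D$-flop} if $D$ is negative on the contracted ray. Termination follows from the discrepancy count of \cite[Theorem 6.17]{KM}. We repeat it, as we need real coefficients and positive characteristic.

\begin{lem}\label{l:term}
For an effective $\R$-divisor $D$ on $Y$, there is no infinite sequence $Y=Y_0\dashrightarrow Y_1\dashrightarrow\cdots$ of $D$-flops.
\end{lem}

\begin{proof}
Write $D=\sum_{j=1}^ld_jD_j$ with $D_j$ prime and $d_l$ the largest coefficient. We argue by induction on $l$, the case $l=0$ being empty. Take a log resolution on which the $D_j$ are disjoint. Scale $D$ down so that $d_l<1$ and the exceptional divisors on this resolution have positive discrepancy for $(Y,D)$. Then $a(E,Y,D)>0$ for every exceptional $E$, and $a(E,Y,D)<1-d_l$ for only finitely many of them.

Let $\Sigma$ be the finite set of positive numbers $1-\sum m_jd_j$, with integers $m_j\ge0$ and $m_l\ge1$. Count the pairs $(E,\xi)$ with $E$ exceptional, $\xi\in\Sigma$ and $a(E,Y_i,D)<\xi$. This number is finite. By the negativity lemma, discrepancies do not decrease under a $D$-flop, and they increase for divisors centered in the flopped locus.

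Suppose that a flopped curve on $Y_{i+1}$ lies in $D_l$. The threefold is smooth at its generic point, so blowing it up gives a divisor with discrepancy in $\Sigma$. Hence the count drops. From some point on, therefore, no flopped curve lies in $D_l$.

Each later flop induces a birational morphism between the normalizations of $D_l$. This morphism lowers the Picard number if $D_l$ contains a flopping curve. So eventually $D_l$ contains neither flopping nor flopped curves, and it is trivial on the contracted rays. The remaining flops are $(D-d_lD_l)$-flops, and induction applies.
\end{proof}

A divisor $M$ on $Y$ is \textit{mobile} if $f^*f_*\cO_Y(M)\to\cO_Y(M)$ is surjective in codimension one. Let $\Mov(Y/Z)\subset N^1(Y/Z)_\R$ be the closed convex cone generated by mobile divisors. The remaining arguments follow the chamber decompositions of Kawamata--Matsuki \cite{KaM} and Hu--Keel \cite{HK}.

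\begin{prop}\label{p:mov}
There are finitely many Gorenstein minimal models $Y_1,\dots,Y_m$ of $Z$, each obtained from $Y$ by flops, such that
\[
\Mov(Y/Z)=\Nef(Y_1/Z)\cup\dots\cup\Nef(Y_m/Z).
\]
\end{prop}

\begin{proof}
Each such nef cone lies in $\Mov(Y/Z)$. For the other inclusion we use induction on $\rho=\dim N^1(Y/Z)_\R$, the case $\rho=0$ being clear. By compactness of the unit sphere, it suffices to cover a neighborhood in $\Mov(Y/Z)$ of each non-zero class $\delta$.

An extremal ray on which $\delta$ is negative is also negative for some mobile divisor. Its curves lie in a base locus of codimension at least two, so its contraction is small. Since $f$ is birational, $\delta$ is represented by an effective $\R$-divisor. By Proposition \ref{p:flop} and Lemma \ref{l:term}, we may assume after flops that $\delta$ is nef on $Y$.

Consider the face of $\Nef(Y/Z)$ that contains $\delta$ in its relative interior. By Proposition \ref{p:bpf}, it defines a crepant contraction $Y\to Z'$ over $Z$. The class $\delta$ is the pullback of a class on $Z'$ that is ample over $Z$. As $\delta\ne0$, we have $\dim N^1(Y/Z')_\R<\rho$. By induction, there are finitely many models $Y_j$, obtained by flops over $Z'$, whose nef cones over $Z'$ cover $\Mov(Y/Z')$.

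Any $\delta'\in\Mov(Y/Z)$ is thus nef over $Z'$ on some $Y_j$. Each $Y_j$ has finitely many extremal rays over $Z$, and $\delta$ is positive on those not contracted over $Z'$. If $\delta'$ is close to $\delta$, it is positive on these rays too. Then $\delta'\in\Nef(Y_j/Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
(1) For a Weil divisor $B$ on $Z$, let $M(B)$ be the divisor on $Y$ with $\cO_Z(B)\cdot\cO_Y=\cO_Y(M(B))$ in codimension one. It is the largest mobile divisor with pushforward $B$, and $f_*\cO_Y(M(B))=\cO_Z(B)$.

Let $\Pi$ be the set of $\R$-divisors $P$ on $Y$ with $f_*P=D$ whose class lies in $\Mov(Y/Z)$. By Propositions \ref{p:bpf} and \ref{p:mov}, the cone $\Mov(Y/Z)$ is rational polyhedral. So $\Pi$ is a rational polyhedron, and it contains $M(D)$.

A rational point $P\in\Pi$ is semiample over $Z$ on some $Y_j$. Hence $nP$ is mobile for divisible $n$. The divisor $nP+nM(-D)$ is then mobile with pushforward zero, so it is at most $M(0)=0$. Thus $P\le-M(-D)$ on $\Pi$. Consequently the sum of the coefficients attains its maximum on $\Pi$ at a rational point, which we again call $P$.

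Choose $n$ and $j$ such that $nP$ is Cartier and relatively free on $f_j\colon Y_j\to Z$. For every $l\ge1$ we have $lnP\le M(lnD)$, and $M(lnD)/ln$ belongs to $\Pi$. Maximality forces $lnP=M(lnD)$. Therefore
\[
\cR(Z,nD)=\bigoplus_{l\ge0}f_{j*}\cO_{Y_j}(lnP).
\]
This algebra is finitely generated, and hence so is $\cR(Z,D)$.

\par\vspace{1mm}
(2) Let $Y'$ be any minimal model of $Z$. Both $Y$ and $Y'$ extract exactly the crepant divisors over $Z$, so they are isomorphic in codimension one. The transform of an ample divisor on $Y'$ lies in $\Mov(Y/Z)$. It is therefore semiample over $Z$ on some $Y_j$, where it defines a birational morphism $Y_j\to Y'$ contracting no divisor. Since $Y'$ is $\Q$-factorial, this is an isomorphism.
\end{proof}

By a \textit{flopping contraction} we mean a small crepant morphism $h\colon X\to Z$, together with a $\Q$-Cartier Weil divisor $D$ such that $-D$ is $h$-ample.

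\begin{cor}
Let $X$ be a projective Gorenstein canonical threefold.
\begin{enumerate}
\item Every flopping contraction $h\colon X\to Z$ has a flop.
\item If $X$ has a projective crepant resolution, then all its minimal models are smooth.
\end{enumerate}
\end{cor}

\begin{proof}
The flop in (1) is $\Proj\cR(Z,h_*D)$. For (2), use Theorem \ref{t:main} (2) and Proposition \ref{p:flop}.
\end{proof}

\begin{cor}
Let $A$ be the local ring of a Gorenstein canonical threefold at an isolated singular point. Then the symbolic Rees algebra $\bigoplus_{n\ge0}\mathfrak p^{(n)}$ is Noetherian for every prime ideal $\mathfrak p\subset A$ of height one.
\end{cor}

\begin{pro}
\end{pro}
\begin{proof}
Take a normal projective compactification. By \cite{KW}, it is resolved by blowing up a subscheme supported on its singular locus. Omit the component of this subscheme at the given point. The resulting blow-up is a projective Gorenstein canonical threefold having $A$ as a local ring, and Theorem \ref{t:main} applies to it.
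\end{proof}

Projectivity entered through Theorem \ref{t:Keel}. Our results therefore leave out non-isolated points which are not cDV and do not lie on a projective Gorenstein canonical threefold, if such points exist. The Cohen--Macaulay hypothesis on $X$ is used more seriously, in Lemma \ref{l:cone}.

\begin{quest}
Let $p=2$ or $3$, and let $X$ be a canonical threefold with $K_X$ Cartier which is not Cohen--Macaulay. Does $X$ have a minimal model?
\end{quest}

\end{document}
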